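\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\pp}{\partial}
\newcommand{\rr}{\mathsf r}
\newcommand{\nn}{\mathsf n}
\newcommand{\mm}{\mathsf m}
\newcommand{\UU}{\mathbf U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Global solutions of the critical heat equation]{On the Galaktionov--King Problem in Dimension Four}
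\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy critical heat equation
\[
\begin{cases}u_t=\Delta u+u^3&\text{in }\Omega\times(0,\infty),\\ u=0&\text{on }\pp\Omega\times(0,\infty)\end{cases}
\]
in an arbitrary smooth bounded domain $\Omega\subset\R^4$. We prove that every nonnegative global solution either converges to a steady state or splits into bubbles of comparable sizes that stay away from each other and from the boundary. The growth of $\|u(t)\|_{L^\infty}$ is decided by the least eigenvalue $\rho$ of the Green matrix of the bubbling points. It is $Ce^{2\sqrt{\rho t}}$ if $\rho>0$ and $Ct/\sqrt{\ln t}$ at a regular zero of $\rho$, with explicit constants, and all such configurations are realized. In star-shaped domains there is no other infinite time blow-up. No symmetry and no restriction on the energy are assumed.
\end{abstract}
\maketitle
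\tableofcontents

\section{Introduction and main results}

The semilinear heat equation
\[
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\Omega\times(0,T),\qquad u=0\quad\text{on }\pp\Omega\times(0,T),
\]
where $p>1$ and $\Omega\subset\R^n$, has been a model of singularity formation ever since Fujita's paper \cite{Fu}. It is the gradient flow of
\[
E(u)=\frac12\int_\Omega|\nabla u|^2-\frac1{p+1}\int_\Omega|u|^{p+1},\qquad\text{so that}\qquad\frac{d}{dt}E(u(t))=-\int_\Omega u_t^2 .
\]
The monograph \cite{QS} covers the general theory.

For $p=\frac{n+2}{n-2}$ the energy is scale invariant, and a solution may concentrate along rescaled Aubin--Talenti steady states, called bubbles. In finite time this produces type II blow-up. Schweyer \cite{Sch} constructed it for $n=4$, and Wang and Wei \cite{WW} ruled it out for positive solutions when $n\ge7$.

Concentration in infinite time is tied to the threshold solutions of Ni, Sacks and Tavantzis \cite{NST}, which separate decay from finite time blow-up. In the unit ball, radial threshold solutions are global and unbounded \cite{GV}. Galaktionov and King \cite{GK} found that they grow polynomially if $n\ge5$ and exponentially if $n=3$, while for $n=4$
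\begin{equation}\label{GK}
\ln\|u(t)\|_{L^\infty}=(2+o(1))\sqrt t .
\end{equation}
What replaces this picture without symmetry? Compactness arguments decompose a global solution into bubbles \cite{Str,Su,Ish,Ar}, but do not tell where the bubbles are or how large they are. For $n\ge5$, Cort\'azar, del Pino and Musso \cite{CDM} constructed solutions that bubble at any points whose Green matrix is positive definite, and they expressed the belief that bubble towers cannot form as $t\to\infty$. Ageno and del Pino \cite{AD} gave a construction for $n=3$. We know of neither a construction nor a classification in general four-dimensional domains.

In the whole space, Fila and King \cite{FK} predicted infinite time blow-up for $n=3,4$. Such solutions were built by del Pino, Musso and Wei \cite{DMW} for $n=3$ and by Wei, Zhang and Zhou \cite{WZZ} for $n=4$. The latter work exhibits the special difficulty of dimension four: the scale obeys a non-local equation with a borderline kernel. On the side of rigidity in $\R^n$, $n\geq 7$, Collot, Merle and Rapha\"el \cite{CMR} classified the flow near one bubble. Kim and Merle \cite{KM} treated several bubbles that are assumed not to collide, and discovered a second rate at degenerate configurations. For radial solutions in dimensions $3,4,5$, towers were excluded by T.~Kim \cite{TK}.

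Here we address the problem for
\begin{equation}\label{eq}
\begin{cases}u_t=\Delta u+u^3&\text{in }\Omega\times(0,\infty),\\ u=0&\text{on }\pp\Omega\times(0,\infty),\\ u(\cdot,0)=u_0\ge0,&u_0\in L^\infty(\Omega),\end{cases}
\end{equation}
where $\Omega\subset\R^4$ is any smooth bounded domain. The bubbles are
\[
U_{\mu,\xi}(x)=\frac{2\sqrt2\,\mu}{\mu^2+|x-\xi|^2}.
\]
Let $G(x,y)=|x-y|^{-2}-H(x,y)$ be the Dirichlet Green function, and let $\Omega_k$ be the set of $k$-tuples of distinct points of $\Omega$. For $q\in\Omega_k$ define the matrix $\cM(q)$ of Bahri, Li and Rey \cite{BLR} by
\[
\cM_{ii}=H(q_i,q_i),\qquad\cM_{ij}=-G(q_i,q_j)\quad(i\ne j).
\]
Its least eigenvalue $\rho(q)$ is simple and has a unit eigenvector $b(q)$ with positive entries. We call $q$ \emph{singular} if $\rho(q)=0$ and $\nabla\rho(q)=0$. Finally set
\[
\Lambda(q)=\lim_{R\to0}\Big(\frac1{2\pi^2}\int_{\Omega\setminus\bigcup_jB_R(q_j)}\Big(\sum_jb_jG(x,q_j)\Big)^2dx+\ln R\Big)-\sum_jb_j^2\ln b_j-\frac76 .
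\]

\begin{theorem}\label{thm1}
Let $u$ be a global solution of \eqref{eq}. Either $u(t)$ converges in $C^2(\bar\Omega)$ to a steady state, or the following holds. There are $k\ge1$ and $C^1$ functions $\mu=(\mu_1,\dots,\mu_k)$, $\xi=(\xi_1,\dots,\xi_k)$ of large $t$, with $\mu(t)\to0$ and $\xi(t)$ in a compact subset of $\Omega_k$, such that
\begin{equation}\label{profile}
\Big\|u-\sum_jU_{\mu_j,\xi_j}\Big\|_{H^1(\Omega)}+|\mu|\,\Big\|u-\sum_jU_{\mu_j,\xi_j}\Big\|_{L^\infty(\Omega)}\to0,\qquad\frac{\mu}{|\mu|}-b(\xi)\to0 .
\end{equation}
In this case exactly one of the following alternatives holds.
\begin{itemize}
\item[(i)] $\xi(t)\to q$ with $\rho(q)>0$, and
\[
\mu_j(t)=(1+o(1))\,b_j(q)\,e^{\Lambda(q)}\,e^{-2\sqrt{\rho(q)t}}.
\]
\item[(ii)] $\xi(t)\to q$ with $\rho(q)=0$, $\nabla\rho(q)\ne0$, and
\[
\mu_j(t)=(1+o(1))\,\frac{b_j(q)}{2\sqrt3\,|\nabla\rho(q)|}\,\frac{\sqrt{\ln t}}{t}.
\]
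\item[(iii)] Every limit point of $\xi(t)$ is singular, and $\ln(1/|\mu(t)|)=o(\sqrt t)$.
\end{itemize}
\end{theorem}

By \eqref{profile}, $\|u(t)\|_{L^\infty}=(2\sqrt2+o(1))/\min_j\mu_j(t)$. Our second result is the converse.

\begin{theorem}\label{thm2}
Let $k\geq1$ and let $q\in\Omega_k$ be non-singular with $\rho(q)\ge0$. Then \eqref{eq} has a positive global solution that satisfies \eqref{profile} with $\xi(t)\to q$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ be star-shaped. Then every global solution of \eqref{eq} tends to zero or blows up as in {\rm(i)} or {\rm(ii)}. A configuration $q\in\Omega_k$ is the limit of the bubbling points of some global solution if and only if $\rho(q)\ge0$.
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item For the center of the unit ball, $\rho=1$ and $\Lambda=-23/12$. So \eqref{GK} sharpens to $e^{-2\sqrt t}\|u(t)\|_{L^\infty}\to2\sqrt2\,e^{23/12}$.
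\item For $k\ge2$, $\rho$ tends to $-\infty$ when two points collide in the interior, and it is positive when the points are far apart and near $\pp\Omega$. Hence (ii) occurs in every star-shaped domain for every $k\ge2$.
\item Alternative (iii) needs $k\ge2$ and a domain in which $0$ is a critical value of $\rho$. We do not know whether it occurs, and we prove neither convergence of $\xi(t)$ nor an exact rate in that case. Solutions with finite existence time are not considered.
\end{itemize}
\end{remark}

The main difficulty is that nothing is known at the outset about the configuration. Bubbles may sit on each other or on a steady state, form clusters, approach the boundary, or have unrelated sizes. We therefore subtract only \emph{one} bubble from $u$. By convexity of $u\mapsto u^3$, everything else enters the linearized equation as a nonnegative source, and this source pushes the scale up. The resulting inequality, Proposition \ref{one}, holds in $L^1$ type norms and needs no isolation of the bubble.

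A second difficulty is the non-local dynamics found in \cite{WZZ}, caused by the fact that $\pp_\mu U_{\mu,\xi}$ just fails to lie in $L^2(\R^4)$. We do not invert the non-local operator. We follow the pairing of $u$ with $\pp_\mu U_{\mu,\xi}$, which stores the memory of the tail and satisfies a local equation.

The third difficulty is the boundary, since moving planes are not available in a general domain. We show that two bubbles close to each other cannot move, and that an isolated bubble which is the nearest one to $\pp\Omega$ is repelled.

Several ideas are borrowed. Section \ref{sec2} adapts the continuity argument of Ishiwata \cite{Ish}, see also \cite{Ar}. The energy inequality of Lemma \ref{energy} follows Bahri and Coron \cite{BC} and Brendle \cite{Br}. Controlling modulation errors by the dissipation is the method of \cite{CMR,KM}. The mechanism behind (ii) is the one that Kim and Merle \cite{KM} found for sign-changing solutions in $\R^n$, $n\ge7$.

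\medskip\noindent\textbf{Notations:}
\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. We write $\|f\|=\|\nabla f\|_{L^2}$, and $\ip\cdot\cdot$ is the $L^2$ or Euclidean product. Functions in $H^1_0$ are extended by zero, and $f^{r,x_0}(y)=rf(x_0+ry)$.
\item In the domain under consideration, $d$ is the distance to the boundary, $\cK$ is the inverse of the Dirichlet operator $-\Delta$, and $Pf$ is $f$ minus the harmonic extension of its boundary values.
\item $v=u_t$ and $\delta(t)=\|v(t)\|_{L^2}$. The smooth cut-off $\eta\ge0$ equals $1$ on $[0,1]$ and $0$ on $[\frac32,\infty)$.
\item $W=U_{1,0}$, $Z_a=\pp_aW$ for $a\le4$, $Z_5=W+y\cdot\nabla W$, and $E_*=\frac14\int W^4=\frac{8\pi^2}3$.
\item Given $(\mu,\xi)$ we put $U=U_{\mu,\xi}$, $Z=\pp_\mu U$, $Y=\nabla_\xi U$, $\rr=\mu+|x-\xi|$, $z=u-U$ and
\[
N=u^3-U^3-3U^2z=(u+2U)z^2\ge\max\{|z|^3,2Uz^2\}.
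\]
An index $i$ refers to $(\mu_i,\xi_i)$, and $\varepsilon_{ij}=\int_{\R^4}U_i^3U_j=\varepsilon_{ji}$.
\item We will use $\int U^3=8\sqrt2\pi^2\mu$, $\int U\pp_\mu Z=-\frac{40}3\pi^2$ and $\int Y\otimes Y=E_*I$, the integrals being over $\R^4$.
\end{itemize}

\section{Bubble decomposition}\label{sec2}

\subsection{Stationary profiles}
A \emph{profile} of a bounded sequence $f_l\in H_0^1(\Omega)$ is a nonzero weak limit in $\dot H^1(\R^4)$ of a subsequence of $f_l^{r_l,x_l}$. It is supported in the limit of the domains $(\Omega-x_l)/r_l$, which is $\R^4$, a half-space or a rescaled copy of $\Omega$. We call a bounded sequence $f_l\ge0$ \emph{stationary} if each profile $F$ solves $\Delta F+F^3=0$ in its limit domain.

Such a profile does not exist in a half-space \cite{EL}, and in $\R^4$ it is some $U_{\mu,\xi}$ \cite{CGS}. It always satisfies $\|F\|^2=\int F^4\ge4E_*$. Hence the profile decomposition of \cite{So,Ge} has finitely many terms. Along a subsequence,
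\begin{equation}\label{dec}
\begin{gathered}
f_l=f_\infty+\sum_{j=1}^kU_{\mu_{jl},\xi_{jl}}+g_l,\qquad\|g_l\|_{L^4}\to0,\qquad\frac{\mu_{jl}}{d(\xi_{jl})}\to0,\qquad\varepsilon_{ij}\to0\ (i\neq j),\\
\frac14\int f_l^4\to E(f_\infty)+kE_*,\qquad E(f_l)=\frac14\int f_l^4+\frac12\|g_l\|^2+o(1),
\end{gathered}
\end{equation}
where $f_\infty\ge0$ is a steady state, possibly zero.

\begin{lemma}\label{prop}
Let $u_l\ge0$ solve the Dirichlet problem on $[s_l,t_l]$, be uniformly bounded in $H_0^1$, and satisfy $\int_{s_l}^{t_l}\|\pp_tu_l\|_{L^2}^2\to0$. If $u_l(s_l)$ is stationary, so is $u_l(t_l)$.
\end{lemma}
\begin{proof}
Let $\tilde u_l(\tau)=u_l(t_l+r_l^2\tau)^{r_l,x_l}$ and $\tilde u_l(0)\rightharpoonup F$. The dissipation is scale invariant, so $\|\tilde u_l(\tau)-\tilde u_l(0)\|_{L^2}\to0$ uniformly for those $\tau\in[-1,0]$ where $\tilde u_l$ is defined. If $t_l-s_l\le r_l^2$ along a subsequence, $F$ is a profile of $u_l(s_l)$. Otherwise $\tilde u_l\to F$ in $L^3_{loc}(\R^4\times[-1,0])$, and we pass to the limit in the equation.
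\end{proof}

Let now $u$ be a global solution of \eqref{eq}. Negative energy forces finite time blow-up \cite[Section 17]{QS}. So $E(u(t))$ decreases to some $E_\infty\ge0$, and $\int_1^\infty\delta^2<\infty$.

\begin{lemma}\label{bounded}
We have $\sup_{t\ge1}\|u(t)\|<\infty$, and $u(t_l)$ is stationary whenever $t_l\to\infty$. Moreover $\int u(s_l)^4\to4E_\infty$ for some $s_l\to\infty$.
\end{lemma}
\begin{proof}
Choose $s_l\to\infty$ with $\delta(s_l)\to0$. The identity $\frac12\int u^4=2E(u)+\int uv$ shows that $u(s_l)$ is bounded and that $\int u(s_l)^4\to4E_\infty$. Since $\delta(s_l)\to0$, this sequence is stationary. Suppose that for infinitely many $l$ there is a first time $t_l>s_l$ with $\int u(t_l)^4=4E_\infty+1$. By Lemma \ref{prop}, $u(t_l)$ is stationary, which contradicts the last identity in \eqref{dec}. So $u$ is bounded in $H^1_0$, and Lemma \ref{prop} gives the rest.
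\end{proof}

\subsection{Choice of the parameters}
Let $\ell_{\mu,\xi}(f)\in\R^5$ have the components $\int f^{\mu,\xi}(y)\eta(|y|)Z_a(y)\,dy$. We impose the orthogonality condition
\begin{equation}\label{orth}
\ell_{\mu,\xi}(u-U_{\mu,\xi})=0 .
\end{equation}
The matrix $(\int\eta Z_aZ_{a'})$ is invertible. So if $u^{\mu',\xi'}$ is close to $W$ in $L^2(B_2)$, the implicit function theorem gives a unique solution of \eqref{orth} with $|\mu-\mu'|+|\xi-\xi'|\ll\mu'$. Fix a small $\epsilon_*$. We call $(\mu,\xi)$ a \emph{bubble of $u(t)$} if \eqref{orth} holds and
\[
\mu\le\mu_*,\qquad2\mu\le d(\xi),\qquad\|u(t)^{\mu,\xi}-W\|_{L^2(B_2)}\le\epsilon_* .
\]

\begin{lemma}\label{bubbles}
For $\mu_*$ small and $t_*$ large the following hold.
\begin{itemize}
\item[(a)] If $(\mu_l,\xi_l)$ is a bubble of $u(t_l)$, $t_l\to\infty$ and $\mu_l\to0$, then $\mu_l/d(\xi_l)\to0$ and $u(t_l)^{\mu_l,\xi_l}\rightharpoonup W$. Two such sequences that differ for each $l$ satisfy $\varepsilon_{ij}\to0$. The parameters in \eqref{dec} may be taken to be bubbles.
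\item[(b)] For $t\ge t_*$ the number of bubbles is bounded. Each lies on a $C^1$ curve of bubbles, which continues in both directions while $\mu<\mu_*$ and $t>t_*$, and
\begin{equation}\label{speed}
|\dot\mu|+|\dot\xi|\lesssim\delta .
\end{equation}
\item[(c)] For $t\ge t_*$, $u(x,t)\lesssim\max\{1,\max_j1/\rr_j(x,t)\}$, where $j$ runs over the bubbles of $u(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The limit is a profile whose scale tends to zero, so it is some $U_{\mu',\xi'}$. It is close to $W$ and satisfies \eqref{orth} with $(\mu,\xi)=(1,0)$, so it equals $W$. The other statements follow from local existence and uniqueness for \eqref{orth}.

(b) By (a) and the $H^1$ bound, the number of bubbles is bounded and the last two inequalities in the definition are strict. Thus the implicit function theorem continues each bubble. Differentiating \eqref{orth} gives a uniformly invertible linear system for $(\dot\mu,\dot\xi)/\mu$ with right side $O(\delta/\mu)$.

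(c) Otherwise $r_lu(x_l,t_l)\to\infty$ with $t_l\to\infty$ and $r_l=\min\{1,\min_j\rr_j(x_l,t_l)\}$. The doubling lemma \cite[Lemma 5.1]{PQS} gives $(x_l',t_l')$ at parabolic distance $o(r_l)$ from $(x_l,t_l)$ such that $\lambda_l=1/u(x_l',t_l')=o(r_l)$ and $u\le2/\lambda_l$ within parabolic distance $\lambda_l$ of $(x'_l,t'_l)$. By parabolic regularity, $u(t_l')^{\lambda_l,x_l'}$ has a nonzero limit. So $u(t_l')$ has a bubble with $\rr(x_l',t_l')=O(\lambda_l)$. By \eqref{speed} it continues to time $t_l$ with $\rr(x_l,t_l)=o(r_l)$, a contradiction.
\end{proof}

\section{A differential inequality for one bubble}

In this section $D\subset\R^4$ is a smooth bounded domain and $D'\Subset D$. The function $u\ge0$ is a classical solution of $u_t=\Delta u+u^3$ in $\bar D$, with no boundary condition, and $\delta(t)$ is any upper bound for $\|v(t)\|_{L^2(D)}$. For a constant vector $a\in\R^4$ set
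\[
V=Z+a\cdot Y,\qquad\cF=\ip u{PV}+\tfrac{40}3\pi^2\mu,\qquad\psi=\int_DN\rr^{-2}d+\int_{\pp D}u .
\]
The quantity $\psi$ measures the field that the rest of the solution exerts on the bubble.

\begin{prop}\label{one}
Given $C_0$, there are $\epsilon,c,C>0$ with the following property. Assume $|a|\le\epsilon$, and let $(\mu,\xi)$ be a $C^1$ curve with $\xi\in D'$ that satisfies \eqref{orth} and
\[
\|u\|_{H^1(D)}\le C_0,\quad|\dot\mu|+|\dot\xi|\le C_0\delta,\quad\mu+\|u^{\mu,\xi}-W\|_{L^2(B_2)}\le\epsilon,\quad u\le C_0/\mu\ \text{ in }B_{4\mu}(\xi).
\]
Then
\begin{align}
\ip v{PV}&\ge c\psi-C\mu-C\mu|\ln\mu|\delta^2,\label{static}\\
\frac d{dt}\big(\cF+E_*\,a\cdot\xi\big)&\ge c\psi-C\mu-C\delta^2.\label{dynamic}
\end{align}
\end{prop}
\begin{proof}
As $\mu\to0$, both $PU/\mu$ and $PV$ converge to $2\sqrt2\,G_D(\cdot,\xi)$ in $C^1$ away from $\xi$. By the maximum principle and Hopf's lemma,
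\begin{gather*}
0\le U-PU\lesssim\mu,\qquad PU\sim\mu\rr^{-2}d,\qquad|V-PV|\lesssim1,\qquad|\pp_t(V-PV)|\lesssim\delta,\\
|PV|\lesssim\rr^{-2}d,\qquad PV\gtrsim\rr^{-2}d\ \text{ outside }B_{2\mu}(\xi),\qquad|\pp_tPV|\lesssim\delta\rr^{-3}.
\end{gather*}
Let $h$ be the harmonic extension of $u|_{\pp D}$. Then
\begin{equation}\label{rep}
z=\cK(3U^2z+N-v)+h-(U-PU).
\end{equation}

\noindent\textbf{Step 1. Size of $z$ near the bubble.}
Near $\pp D$ we have $U^2\lesssim\mu^2$. Elsewhere we use $N\ge2Uz^2$ and the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{U2z}
\int_DU^2|z|\lesssim\mu^2+\psi^{1/2}\Big(\int_DU^3\rr^2\Big)^{1/2}\lesssim\mu\psi+\mu .
\end{equation}
Put $\|f\|_*=\mu^{-1}\int_{\R^4}|f|U^3$, and extend functions on $D$ by zero. Let $\cK_0=(-\Delta)^{-1}$ on $\R^4$. The kernels of $\cK$ and $\cK_0-\cK$ are nonnegative and symmetric, so
\[
\|\cK f\|_*\lesssim\int_D|f|\rr^{-2}d,\qquad\|(\cK_0-\cK)f\|_*\lesssim\int_D|f|,\qquad\|h\|_*\lesssim\int_{\pp D}u .
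\]
Lemma \ref{lin1}, \eqref{rep} and \eqref{U2z} now give
\[
\|z\|_*\lesssim\|z-\cK_0(3U^2z)\|_*\lesssim\psi+\mu+|\ln\mu|^{1/2}\delta .
\]
In $B_{4\mu}(\xi)$ we have $|\Delta z|\le|v|+C\mu^{-2}|z|$. By the interior elliptic estimate, $s=\mu^{-2}\|z\|_{L^2(B_{2\mu}(\xi))}$ satisfies $s\lesssim\|z\|_*+\delta$. Also $\mu s\le\epsilon$ by assumption. Hence
\begin{equation}\label{core}
\mu^{-2}\int_{B_{2\mu}(\xi)}N\lesssim\mu s^2\lesssim\epsilon(\psi+\mu)+\mu|\ln\mu|\delta^2 .
\end{equation}

\noindent\textbf{Step 2. Proof of \eqref{static}.}
Since $\Delta PV=-3U^2V$, integration by parts gives
\[
\ip v{PV}=\int_DN\,PV+\int_{\pp D}u|\pp_\nu PV|-2\int_DU^3V-\int_D(U^3+3U^2z)(V-PV).
\]
The third term is $O(\mu^3)$ because $\int_{\R^4}U^3V=0$. The fourth is $O(\mu\psi+\mu)$ by \eqref{U2z}. The first two are at least $c\psi$ minus a multiple of the left side of \eqref{core}. This proves \eqref{static} for small $\epsilon$.

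\noindent\textbf{Step 3. Proof of \eqref{dynamic}.}
By parity and the integrals listed in the notations,
\[
\ip U{\pp_tPV}=\int_{\R^4}U\pp_tV+O(\mu\delta)=-\tfrac{40}3\pi^2\dot\mu-E_*\,a\cdot\dot\xi+O(\mu\delta).
\]
Therefore
\begin{equation}\label{Fdot}
\frac d{dt}(\cF+E_*\,a\cdot\xi)=\ip v{PV}+O\Big(\mu\delta+\delta\int_D|z|\rr^{-3}\Big).
\end{equation}
We have $\cK(\rr^{-3})\lesssim d/\rr$, and $\int_DN+\int_{\pp D}u\lesssim1$. So \eqref{rep} and the Cauchy--Schwarz inequality give
\[
\int_D|z|\rr^{-3}\lesssim\int_D(U^2|z|+N+|v|)\rr^{-1}d+\int_{\pp D}u+\mu\lesssim\psi^{1/2}+\delta+\mu .
\]
Now \eqref{dynamic} follows from \eqref{static} and Young's inequality.
\end{proof}

\section{Excluding towers and boundary bubbles}

We return to the global solution $u$. All the quantities $\|u\|$ and $\int\delta^2dt$, as well as \eqref{speed}, are scale invariant. So Proposition \ref{one} may be applied to rescalings of $u$.

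\subsection{Towers}
Call a bubble $i$ \emph{crowded} if another bubble $j$ satisfies $\mu_j+|\xi_j-\xi_i|\le6\mu_i$. If it is not crowded, Lemma \ref{bubbles}(c) gives $u\lesssim1/\mu_i$ in $B_{4\mu_i}(\xi_i)$.

\begin{lemma}\label{background}
Let $t_l\to\infty$, $r_l\leq1$, and let $u(t_l)^{r_l,x_l}\rightharpoonup F\ne0$. There is no sequence of bubbles of $u(t_l)$ with the following properties: $\mu_l/r_l\to0$; $(\xi_l-x_l)/r_l$ tends to an interior point of the limit domain; and for each $T$ and large $l$ the bubble is not crowded on $[t_l,t_l+Tr_l^2]$.
\end{lemma}
\begin{proof}
Rescale by $r_l$, and let $D$ be a small ball centered at that interior point. Fix $T$. Since the dissipation tends to zero, uniformly on $[0,T]$ the scale of the bubble tends to $0$, its center tends to the center of $D$, and $z\to F$ in $L^2(D)$. As $F>0$ in $D$ and $N\ge|z|^3$, we get $\psi\ge c_1>0$ for large $l$, with $c_1$ independent of $T$. Also $|\cF|\lesssim1$. Integrating \eqref{dynamic} with $a=0$ gives $T\lesssim1$, which is absurd.
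\end{proof}

\begin{lemma}\label{notower}
Bubbles of sufficiently small scale are not crowded at large times.
\end{lemma}
\begin{proof}
Suppose there are crowded bubbles of scales $r_l\to0$ at times $t_l\to\infty$. We may assume that no bubble of scale at most $r_l/2$ is crowded on $[t_l,t_l+lr_l^2]$. Indeed, if one is, we replace $(r_l,t_l)$ by its scale and time, and repeat. The times stay bounded in this process, and $u$ is bounded on bounded time intervals, so it stops.

By Lemma \ref{bubbles}(a), the bubble that causes the crowding has scale $o(r_l)$. By \eqref{speed} its scale remains $o(r_l)$ on $[t_l,t_l+Tr_l^2]$. This contradicts Lemma \ref{background} with $F=W$.
\end{proof}

\subsection{Boundary bubbles}
We call $d(\xi)$ the \emph{depth} of a bubble.

\begin{prop}\label{boundary}
The depths of the bubbles are bounded below for $t\ge t_*$.
\end{prop}
\begin{proof}
The minimum of $\mu_*$ and all the depths is a positive continuous function of $t$, by Lemma \ref{bubbles}(b). Suppose it is not bounded below, and let $T_h$ be the first time it equals $h$. Then $T_h\to\infty$ as $h\to0$.

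Rescale by $h$, so that the domain is $\Omega^h=\Omega/h$, and let $J$ be the image of $[T_{4h},T_h]$. On $J$ all depths are at least $1$. At the start of $J$ they are at least $4$, and at the end one of them is $1$. Moreover $\int_J\delta^2=o(1)$. Here and below $o(1)$ is uniform on $J$ as $h\to0$.

Bubbles of bounded depth have scale $o(1)$ and are not crowded. Since there are no profiles in a half-space, \eqref{dec} shows the following. On a ball of fixed radius at bounded depth, $u=o(1)$ in $L^3$, and $u$ is the sum of the nearby bubbles up to $o(1)$ in $L^4$.

\noindent\textbf{Step 1. A bubble of depth at most $3$ is isolated.}
Let $r_0$ be a small constant. Suppose that at time $t_0\in J$ we have $d(\xi_i)\le3$ and $|\xi_j-\xi_i|\le r_0$ for some $j\ne i$. Put $x_0=\xi_i(t_0)$ and $D=B_{1/2}(x_0)$. Let $[t_1,t_0]\subset J$ be the maximal interval on which both centers lie in $\bar B_{2r_0}(x_0)$.

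By Lemma \ref{bubbles}(a), $\int_{B_{\mu_j}(\xi_j)}|u-U_i|^3\gtrsim\mu_j$. So $\psi_i\gtrsim\mu_j/r_0^2$, and likewise $\psi_j\gtrsim\mu_i/r_0^2$. Add the inequalities \eqref{dynamic} for the two bubbles, with small vectors $a$ and $a'$. If $r_0$ is small, the terms $C\mu_i+C\mu_j$ are absorbed. Since $\cF_i,\cF_j=o(1)$, we find
\[
a\cdot(\xi_i(t_0)-\xi_i(t_1))+a'\cdot(\xi_j(t_0)-\xi_j(t_1))\ge-o(1).
\]
The vectors are arbitrary, so both centers have moved by $o(1)$. Thus $t_1$ is the start of $J$, and $d(\xi_i(t_1))\le3+o(1)$. This is impossible.

\noindent\textbf{Step 2. An equation for the depth.}
Let $(\mu,\xi)$ be a bubble of depth at most $3$. Put $R=r_0/4$ and $\nn=\nabla d(\xi)$. Balls are now centered at $\xi$. Take $A$ and $\Sigma$ from Lemma \ref{green}, and let
\[
S=\mu+|\ln\mu|^{1/2}\delta .
\]
By \eqref{static} in $B_{1/2}$ if $\delta\le1$, and by the trace inequality otherwise, $\int_{\pp B_{1/2}}u\lesssim S$. Since $u=\cK u^3-\cK v$, Lemma \ref{green}(c) gives
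\begin{equation}\label{L1}
\|u\|_{L^1(B_{2A})}\lesssim S .
\end{equation}
By Step 1, $\|z\|_{L^4(B_{2R})}=o(1)$. So the estimates of Lemma \ref{local} hold with this $S$.

Let $\chi=\eta(2|x-\xi|/R)$, and let $\Xi$ be a smooth solution of $\Delta\Xi=U$ that is radial about $\xi$. Set
\[
\zeta=-\chi\,\nn\cdot\nabla\Xi,\qquad\beta=\int(z\Delta\zeta+z^3\zeta).
\]
Then $|\zeta|\lesssim\mu/\rr$, $|\zeta_t|\lesssim\delta/\rr$ and $\Delta\zeta=\chi\,\nn\cdot Y+O(\mu)\1_{B_R\setminus B_{R/2}}$. In particular $\beta=o(1)$. We compute
\[
\dot\beta=\ip{v-U_t}{\Delta\zeta+3z^2\zeta}+\ip{\Delta z+z^3}{\zeta_t},\qquad\Delta z+z^3=v-3U^2z-3Uz^2 .
\]
Here $\ip{U_t}{\Delta\zeta}=E_*\,\nn\cdot\dot\xi+O(\mu\delta)$ and $\|v-U_t\|_{L^2(B_R)}\lesssim|\ln\mu|^{1/2}\delta$. By \eqref{loc3},
\begin{equation}\label{depth}
\frac d{dt}\big(E_*d(\xi)+\beta\big)=\ip v{\chi\,\nn\cdot Y}+O(\mu\delta+\delta^2+\mu^{1/2}\delta S).
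\end{equation}

\noindent\textbf{Step 3. The bubble of least depth is repelled.}
Assume in addition that all bubbles have depth at least $d(\xi)-1/(4A)$. We claim that the right side of \eqref{depth} is at least $-C\delta^2$. We have
\[
\ip v{\chi\,\nn\cdot Y}=\ip z{[\Delta,\chi]\nn\cdot Y}+\ip N{\chi\,\nn\cdot Y},
\]
and the last term is $O(\mu^{1/2}S^2)$ by \eqref{loc2}. Let $f=\cK(u^3\1_{\Omega^h\setminus B_R})$, which is harmonic in $B_R$. By \eqref{loc2} and Lemma \ref{green}(c),
\[
z=f-(U-PU)+O(\delta+S^2)\quad\text{in }L^1(B_R).
\]
On the support of $\nabla\chi$ we have $Y=2\sqrt2\mu\nabla_\xi|x-\xi|^{-2}+O(\mu^3)$ in $C^1$. For $g$ harmonic in $B_R$, Green's formula gives $\ip g{[\Delta,\chi]\nabla_\xi|x-\xi|^{-2}}=4\pi^2\nabla g(\xi)$. Consequently
\[
\ip v{\chi\,\nn\cdot Y}=8\sqrt2\pi^2\mu\ \nn\cdot\nabla\big(f-(U-PU)\big)(\xi)+O(\mu\delta+\mu^{1/2}S^2).
\]
By Lemma \ref{green}(b), $-\nn\cdot\nabla(U-PU)(\xi)\ge c\mu$. By Lemma \ref{green}(a), $\nn\cdot\nabla f(\xi)\ge-C\int_\Sigma u^3$. The $1/(2A)$-neighborhood of $\Sigma$ stays away from all bubbles, so $u$ is small in $L^4$ there. Hence \eqref{standard} and \eqref{L1} give $\|u\|_{L^{16}(\Sigma)}\lesssim S$ and $\int_\Sigma u^3\lesssim S^2$. Since $\mu^{1/2}S^2\lesssim\mu^{5/2}+\delta^2$, the right side of \eqref{depth} is at least $c\mu^2-C\delta^2$. This proves the claim.

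\noindent\textbf{Step 4. Conclusion.}
Let $\Theta(t)$ be the minimum of $2E_*$ and of the numbers $E_*d(\xi_j)+\beta_j$ over the bubbles of depth at most $3$. It is locally Lipschitz. As $\beta_j=o(1)$, Step 3 applies to any bubble that attains the minimum. So $\dot\Theta\ge-C\delta^2$ almost everywhere. But $\Theta=2E_*$ at the start of $J$, and $\Theta\le E_*+o(1)$ at its end. This is a contradiction.
\end{proof}

\subsection{The first alternative}

\begin{prop}\label{dichotomy}
Either $u(t)$ converges in $C^2(\bar\Omega)$ to a steady state, or for large $t$ there are exactly $k\ge1$ bubbles, $E_\infty=kE_*$, and
\[
u=\UU+w,\qquad\UU=\sum_{j=1}^kPU_j,\qquad\|w\|+|\mu|+\sum_{i\ne j}\varepsilon_{ij}\to0 .
\]
\end{prop}
\begin{proof}
Suppose $u(t_l)\rightharpoonup u_\infty\ne0$ for some $t_l\to\infty$. By Lemmas \ref{background} and \ref{notower} and Proposition \ref{boundary}, the scales of the bubbles of $u(t_l)$ are bounded below. By Lemma \ref{bubbles}(b),(c), $u$ is bounded on $[t_l-1,t_l]$. So $u(t_l)\to u_\infty$ in $C^2(\bar\Omega)$.

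The functional $E$ is analytic on $H_0^1$ and its Hessian at $u_\infty$ is Fredholm. The {\L}ojasiewicz--Simon inequality \cite{Si,Ch} therefore gives $\vartheta,\sigma>0$ such that $(E(u)-E_\infty)^{1-\vartheta}\lesssim\delta$ while $\|u-u_\infty\|\le\sigma$. On such an interval starting at $t_l$ we get $\int\delta\lesssim(E(u(t_l))-E_\infty)^\vartheta\to0$. First exit times $t_l'$ would then satisfy $u(t_l')\to u_\infty$ in $L^2$, hence in $C^2$ by the first paragraph, which is impossible. Thus $\int^\infty\delta<\infty$, and $u(t)\to u_\infty$ in $L^2$ and in $C^2$.

Suppose instead that $u(t)\rightharpoonup0$. By \eqref{dec}, the limit points of the continuous function $\frac14\int u^4$ are integer multiples of $E_*$. So it converges to some $kE_*$, and $E_\infty=kE_*$ by Lemma \ref{bounded}. Then $\|g_l\|\to0$ in \eqref{dec}, and Lemma \ref{bubbles} gives the decomposition. If $k=0$, then $u$ is bounded and tends to $0$ in $C^2$.
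\end{proof}

\section{Balancing the scales}

From now on $\cE=E(u)-kE_*$ and $\varepsilon=\sum_{i\ne j}\varepsilon_{ij}$. The first lemma concerns a single function.

\begin{lemma}\label{energy}
Let $u=\UU+w$ satisfy \eqref{orth} for each $(\mu_i,\xi_i)$, with centers in a fixed compact subset of $\Omega$, and let $v=\Delta u+u^3$. If $\|w\|+|\mu|+\varepsilon$ is small, then
\begin{gather}
\|\Delta\UU+\UU^3\|_{H^{-1}}+\sum_i|\ell_{\mu_i,\xi_i}(w)|\lesssim\varepsilon^{3/4}+|\mu|^2,\qquad\|w\|\lesssim\|v\|_{H^{-1}}+\varepsilon^{3/4}+|\mu|^2,\label{w}\\
\cE+\tfrac14\varepsilon\le C\big(\|v\|_{H^{-1}}^2+|\mu|^2\big).\label{Eupper}
\end{gather}
\end{lemma}
\begin{proof}
We have $|\Delta\UU+\UU^3|\lesssim\sum_{i\ne j}U_i^2U_j+|\mu|\sum_iU_i^2$ and $(U_i^2U_j)^{4/3}\le U_i^3U_j+U_j^3U_i$. By \eqref{orth}, $|\ell_{\mu_i,\xi_i}(w)|\lesssim\int_\Omega|\UU-U_i|U_i^3\lesssim\varepsilon+|\mu|^2$. This proves the first bound. The second follows from Lemma \ref{lin2}(a) and
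\[
\Delta w+3\UU^2w=v-(\Delta\UU+\UU^3)-(3\UU+w)w^2 .
\]
Next, $\|\UU\|^2\le\sum_{i,j}\int_{\R^4}U_i^3U_j=4kE_*+\varepsilon$. Since $0\le\sum U_j-\UU\lesssim|\mu|$,
\[
\int_\Omega\UU^4\ge\int_{\R^4}\Big(\sum U_j\Big)^4-C|\mu|^2\ge4kE_*+4\varepsilon-C|\mu|^2 .
\]
So $E(\UU)\le kE_*-\frac12\varepsilon+C|\mu|^2$. Finally $|E(u)-E(\UU)|\lesssim\|v\|_{H^{-1}}^2+\varepsilon^{3/2}+|\mu|^4$ by \eqref{w}, and \eqref{Eupper} follows.
\end{proof}

For the rest of this section $u$ is a global solution in the second case of Proposition \ref{dichotomy}. Then $\cE>0$ and $\dot\cE=-\delta^2$. Let $(\lambda_l,\phi_l)$ be the Dirichlet eigenpairs of $\Omega$, with $\phi_1>0$, and put $\mm=\int u\phi_1$.

\begin{lemma}\label{mass}
For large $t$, $|\mu|\lesssim\mm+\delta$ and $\cE\lesssim\mm^2$.
\end{lemma}
\begin{proof}
Fix $\sigma>0$. Test $u^3=v-\Delta u$ with a bump function of height $1$ and small radius centered at $\xi_i$. This gives $|\mu|\le\sigma\delta+C_\sigma\mm$ for large $t$. Since $|\phi_l|\le C_l\phi_1$, we have $|\ip v{\phi_l}|\le C_l(\mm+\int u^3)$. Expanding $v$ in eigenfunctions,
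\[
\|v\|_{H^{-1}}\le\sigma\delta+C_\sigma\Big(\mm+\int u^3\Big)\le\sigma\delta+C_\sigma(\mm+|\mu|+\|w\|^3).
\]
By \eqref{w}, \eqref{Eupper} and $\cE>0$, $\|w\|^3=o(\|v\|_{H^{-1}}+|\mu|)$. Combining these bounds with \eqref{Eupper}, we get $\cE\le\sigma\delta^2+C_\sigma\mm^2$ for every $\sigma>0$ and large $t$. Take $1/\sigma=2\lambda_1+1$. As $\dot\mm\ge-\lambda_1\mm$, the ratio $y=\cE/\mm^2$ satisfies $\dot y\le-y+C$, so it is bounded.
\end{proof}

We say that $u(t)$ is \emph{$K$-balanced} if $|\mu|+\sqrt\cE\le K\min_i\mu_i$.

\begin{prop}\label{goodtimes}
There are $K_0$ and $t_l\to\infty$ such that $u(t_l)$ is $K_0$-balanced and $|\xi_i(t_l)-\xi_j(t_l)|\ge1/K_0$ for $i\ne j$.
\end{prop}
\begin{proof}
Proposition \ref{one} applies to each bubble with $D=\Omega$ and $a=0$. Put $I_i=\int u\rr_i^{-2}d$ and $\Phi(s)=s\ln(1/s)$. Then $\mm\lesssim I_i\to0$.

We claim that $\cF_i\sim I_i$. Fix $A\ge2$ so large that $\int_{B_{A\mu_i}(\xi_i)}U_iZ_i\geq2\mu_i$. For large $t$ this ball contributes a positive amount comparable to $\mu_i$ to both $\ip u{PZ_i}$ and $I_i$. Outside it, $PZ_i\sim\rr_i^{-2}d$. This proves the claim.

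The function $\theta=\cK(\rr_i^{-2}d)$ satisfies $\theta\lesssim d\ln(C/\rr_i)$, and $\theta\gtrsim\ln(1/\mu_i)$ in $B_{\mu_i}(\xi_i)$. Since $I_i=\ip{u^3-v}\theta$ and $u^3\lesssim N_i+U_i^3$,
\begin{equation}\label{I}
c\Phi(\mu_i)-C\delta\le I_i\le C(\Phi(\mu_i)+\psi_i+\delta).
\end{equation}

Let $g_i=\cF_i-\sigma(\mm+\sqrt\cE)$ with a small constant $\sigma$. By Lemma \ref{mass}, $g_i\sim I_i$. We have
\[
-\dot\mm=\lambda_1\mm-\int u^3\phi_1\ge\lambda_1\mm-C(\psi_i+\mu_i),\qquad-\frac d{dt}\sqrt\cE\gtrsim\frac{\delta^2}\mm .
\]
As $\mm\to0$ and $\mm+\delta^2/\mm\ge2\delta$, \eqref{dynamic} gives
\[
\dot g_i\ge c(\psi_i+\mm+\delta)-C\mu_i .
\]
Define $\hat\mu_i\to0$ by $\Phi(\hat\mu_i)=g_i$. By \eqref{I}, $\Phi(\mu_i)\lesssim\max\{\Phi(\hat\mu_i),\delta\}$, so $\mu_i\le C\hat\mu_i+o(\delta)$. Therefore
\[
-\frac12\frac d{dt}\sum_i\Big(\ln\frac1{\hat\mu_i}-1\Big)^2=\sum_i\frac{\dot g_i}{\hat\mu_i}\ge c\sum_i\frac{\psi_i+\mm+\delta}{\hat\mu_i}-C .
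\]
The sum of squares tends to infinity, so the left side is nonpositive along some $t_l\to\infty$. At these times $\psi_i+\mm+\delta\lesssim\hat\mu_i$ for every $i$. Then \eqref{I} gives $\Phi(\hat\mu_i)\lesssim\Phi(\mu_i)+\hat\mu_i$, and so $\hat\mu_i\lesssim\mu_i$.

Thus $\mm+\delta\lesssim\min_i\mu_i$ at $t_l$. By Lemma \ref{mass}, $u(t_l)$ is balanced. By \eqref{Eupper}, $\varepsilon\lesssim|\mu|^2$. Since $\varepsilon_{ij}\gtrsim\mu_i\mu_j(|\mu|+|\xi_i-\xi_j|)^{-2}$, the centers are separated.
\end{proof}

\section{Reduced equations for $\mu$, $\xi$: proof of Theorem \ref{thm1}}\label{sec6}

\subsection{The reduced equations}
Let $\cQ\subset\Omega_k$ be compact. We say that a nonnegative solution, global or not, is in the regime $\cS(\cQ,\epsilon)$ on an interval $J$ if there $u=\UU+w$, \eqref{orth} holds for each $i$, and
\[
\xi\in\cQ,\qquad|\mu|+\|w\|\le\epsilon,\qquad\cE\ge0 .
\]
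For small $\epsilon$, \eqref{speed} holds, and $\varepsilon\lesssim|\mu|^2$. We write $\cM=\cM(\xi)$ and $S=|\mu|+\delta$, and define $\cF_i$ with $D=\Omega$, $a=0$. In this subsection constants depend on $\cQ$.

\begin{lemma}\label{laws}
In the regime $\cS(\cQ,\epsilon)$ with $\epsilon$ small,
\begin{align}
\ip v{PZ_i}&=-32\pi^2(\cM\mu)_i+O(S^2),\label{vZ}\\
\ip v{PY_i}&=-16\pi^2\nabla_{\xi_i}\ip{\cM\mu}\mu+O(|\mu|^{1/2}S^2),\label{vY}\\
E(\UU)-kE_*&=16\pi^2\ip{\cM\mu}\mu+O(|\mu|^3),\qquad E(u)=E(\UU)+O(\delta^2+|\mu|^3),\label{Eexp}\\
\dot\cF_i&=-32\pi^2(\cM\mu)_i+O(S^2),\label{scale}\\
\frac d{dt}(E_*\xi_i+\beta_i)&=-16\pi^2\nabla_{\xi_i}\ip{\cM\mu}\mu+O(\delta S+|\mu|^{5/2}),\label{position}
\end{align}
where $|\beta_i|\lesssim\mu_i|\ln\mu_i|^{1/2}(\|w\|+|\mu|)$. Moreover
\begin{equation}\label{Fexp}
\cF_i=\ip\UU{PZ_i}+\tfrac{40}3\pi^2\mu_i+O(\delta+|\mu|^{3/2})=16\pi^2\mu_i\ln(1/\mu_i)+O(S).
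\end{equation}
\end{lemma}
\begin{proof}
By \eqref{w}, $\|w\|\lesssim\delta+|\mu|^{3/2}$. This gives \eqref{Fexp} and the second part of \eqref{Eexp}. It also shows that Lemma \ref{local} holds, with our $S$, in disjoint balls $B^j=B_R(\xi_j)$ of fixed radius. In particular
\[
\int_{B^j}u^3f=8\sqrt2\pi^2\mu_jf(\xi_j)+O(S^2\|f\|_{C^1}),\qquad\int_{\Omega\setminus\bigcup B^j}u^3\lesssim S^2 .
\]
Let $V$ be $Z_i$ or a component of $Y_i$. Since $u^3-3uU_i^2=N_i-2U_i^3$,
\[
\ip v{PV}=\int_{B^i}(N_i-2U_i^3)V-\int_{B^i}u^3(V-PV)+\int_{\Omega\setminus B^i}u^3PV-3\int_{\Omega\setminus B^i}uU_i^2V .
\]
The first and last terms are errors of the stated size, by \eqref{loc2} and $\int_{\R^4}U_i^3V=0$. In the two middle terms we insert
\[
U_i-PU_i=2\sqrt2\mu_iH(\cdot,\xi_i)+O(\mu_i^3),\qquad PU_i=2\sqrt2\mu_iG(\cdot,\xi_i)+O(\mu_i^3)\ \text{ outside }B^i .
\]
These expansions hold in $C^1$ and may be differentiated in $\mu_i$ and $\xi_i$. This proves \eqref{vZ} and \eqref{vY}.

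The same computation with $\UU$ in place of $u$ gives $\pp_{\mu_i}E(\UU)=32\pi^2(\cM\mu)_i+O(|\mu|^2)$. Integration along the ray from $0$ to $\mu$ gives the first part of \eqref{Eexp}.

By \eqref{loc1}, $\int_\Omega|z_i|\rr_i^{-3}\lesssim S$. So \eqref{scale} follows from \eqref{Fdot}. Finally let $\beta_i=\ip{z_i}{PY_i}$. Its bound follows from $|PY_i|\lesssim\mu_i\rr_i^{-3}$ and Hardy's inequality. Since $\ip{\pp_tU_i}{PY_i}=E_*\dot\xi_i+O(\mu_i\delta)$ and $|\pp_tPY_i|\lesssim\delta\rr_i^{-3}$, \eqref{vY} gives \eqref{position}.
\end{proof}

\begin{lemma}\label{ode}
Suppose in addition that $u$ is $K$-balanced on $J$, that $|J|\ge1/K$, and that $\epsilon$ is small depending on $K$. Then there are $C^1$ functions $\tilde\cF_i=\cF_i+O(\cE)$ and $x_i=(1+o(1))\mu_i$ such that $\tilde\cF_i=16\pi^2x_i\ln(1/x_i)$ and
\begin{gather}
\frac d{dt}\tilde\cF_i=-32\pi^2(\cM\mu)_i+O(|\mu|^2),\label{tildeF}\\
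L\dot x=-2\cM x+o(|x|),\qquad L=\ln(1/|x|).\label{x}
\end{gather}
Here $o(1)\to0$ as $|\mu(t)|\to0$, for fixed $K$ and $\cQ$.
\end{lemma}
\begin{proof}
Write the error in \eqref{scale} as $R_i+O(|\mu|^2)$ with $R_i$ continuous and $|R_i|\lesssim\delta^2$. Set $\tilde\cF_i=\cF_i+\int_t^{\sup J}R_i$. This gives \eqref{tildeF}, and $\int_t^{\sup J}\delta^2\le\cE(t)\lesssim|\mu(t)|^2$.

Each $t$ lies in a subinterval of $J$ of any given small length $h$. On it, $\mu$ varies by $O(\sqrt h|\mu|)$ and $\cF_i$ varies by $O(|\mu|)$, and at some point $\delta\lesssim|\mu|/\sqrt h$. Using \eqref{Fexp} at that point, we obtain at time $t$
\[
\tilde\cF_i=16\pi^2\mu_i\ln(1/\mu_i)+O\big(\sqrt h\,|\mu|\ln(1/|\mu|)+|\mu|/\sqrt h\big).
\]
As $h$ is arbitrary, $x_i=(1+o(1))\mu_i$. Then \eqref{x} follows from \eqref{tildeF}.
\end{proof}

\begin{lemma}\label{persist}
For each $K_0$ there are $K$ and $\epsilon$ with the following property. If $u$ is in the regime $\cS(\cQ,\epsilon)$ on $[t_0,t_1]$ and is $K_0$-balanced at $t_0$, then it is $K$-balanced on $[t_0,t_1]$.
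\end{lemma}
\begin{proof}
By continuity we may assume that $u$ is $K$-balanced on the interval, and it suffices to improve the constant. If $t_1-t_0\le1/K$, then $\mu$ changes by at most $C(\cE(t_0)/K)^{1/2}\le\frac12\min\mu_i(t_0)$ for large $K$. So $u$ is $4K_0$-balanced.

Otherwise use \eqref{x}. The matrix $\cM$ is bounded and its off-diagonal entries are at most $-c$. With constants independent of $K$, we get
\[
L\frac d{dt}\frac{x_i}{|x|}\ge c-C\frac{x_i}{|x|}.
\]
So $x_i/|x|$ has a lower bound that depends only on $K_0$ and $\cQ$. By \eqref{Eupper}, $\cE\le C(\delta^2+|x|^2)$. Since $\frac d{dt}\ln|x|=o(1)$, the ratio $y=\cE/|x|^2$ satisfies $\dot y\le-cy+1$. So $y$ also has a bound independent of $K$.
\end{proof}

\begin{lemma}\label{loja}
Suppose that $\cQ$ contains no singular point, and that $u$ is in the regime $\cS(\cQ,\epsilon)$ and $K$-balanced on $J$, with $\epsilon$ small. Then
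\[
|\mu|^2\lesssim\delta,\qquad\int_t^{\sup J}\delta\lesssim\cE(t)^{1/5}.
\]
\end{lemma}
\begin{proof}
A unit null vector of $\cM$ with nonnegative entries must be $b$. In that case $\rho=0$ and $\nabla_\xi\ip{\cM b}b=\nabla\rho\ne0$, where $b$ is frozen in the differentiation. By compactness,
\[
|\mu|^2\lesssim|\mu||\cM\mu|+|\nabla_\xi\ip{\cM\mu}\mu| .
\]
Let $\delta\le1$. We have $\|PZ_i\|_{L^2}\lesssim|\ln|\mu||^{1/2}$ and $\|PY_i\|_{L^2}\lesssim1$. So \eqref{vZ} and \eqref{vY} give $|\mu|^2\lesssim\delta$. By \eqref{Eexp} and \eqref{vZ},
\[
\cE\lesssim|\mu||\ln|\mu||^{1/2}\delta+\delta^2+|\mu|^3\lesssim\delta^{5/4}.
\]
For $\delta\geq1$ both bounds are trivial. Hence $\delta\lesssim\delta^2\cE^{-4/5}=-5\frac d{dt}\cE^{1/5}$ where $\cE>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $u$ be in the second case of Proposition \ref{dichotomy}. By Proposition \ref{boundary} the centers lie in a compact set $\Omega'\subset\Omega$.

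\noindent\textbf{Step 1. Separation and comparable scales.}
Take $K_0$ and $t_l$ from Proposition \ref{goodtimes}. Choose $r<1/K_0$ so small that $\rho\le-1$ whenever two of the centers in $\Omega'$ are within distance $r$. Let $\cQ$ consist of the configurations in $\Omega'$ with mutual distances at least $r/2$. Start at $t_l$ with $l$ large. By Lemma \ref{persist}, $u$ is $K$-balanced while $\xi\in\cQ$.

Use the time $\tau$ given by $d\tau=2\,dt/L$. By \eqref{x}, on a $\tau$-interval of fixed length $|x|$ changes by a bounded factor, and the elapsed time $t$ is comparable to $L$. So $\xi$ moves by $O(\sqrt{L\cE})=o(1)$. If the mutual distances are at least $r$ at $\tau_0$, it follows that
\[
x(\tau_0+\tau)=e^{-\tau\cM(\xi(\tau_0))}x(\tau_0)+o(|x(\tau_0)|),\qquad0\le\tau\le T+1,
\]
for every fixed $T$. The spectral gap of $\cM$ is uniform on $\cQ$, and $\ip xb\gtrsim|x|$. Thus $x/|x|=b(\xi)+O(e^{-cT})+o(1)$ on $[\tau_0+T,\tau_0+T+1]$. This interval contains a time with $\delta^2\lesssim|x|^2/L$. There, \eqref{Eexp} and $\cE>0$ give
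\[
\rho(\xi(\tau_0))\ge-Ce^{-cT}-o(1).
\]
So the mutual distances never decrease to $r$. Hence $u$ is $K$-balanced for all large $t$, and
\begin{equation}\label{align}
\frac\mu{|\mu|}-b(\xi)\to0,\qquad\liminf_{t\to\infty}\rho(\xi(t))\ge0,\qquad L\dot L=2\rho(\xi)+o(1).
\end{equation}
The last relation is \eqref{x} paired with $x$.

By Lemma \ref{bubbles}(c) and parabolic regularity, $|\nabla u|\lesssim|\mu|^{-2}$. The same holds for $\sum U_j$. So convergence in $L^4$ gives the $L^\infty$ part of \eqref{profile}.

If all limit points of $\xi(t)$ are singular, \eqref{align} gives (iii). Otherwise let $q$ be a non-singular limit point. Lemma \ref{loja}, applied in a neighborhood of $q$, shows that
\begin{equation}\label{conv}
\xi(t)\to q,\qquad|\xi(t)-q|\lesssim|\mu|^{2/5},\qquad\int^\infty|\mu|^2<\infty .
\end{equation}
From now on $\rho\ge0$, $\nabla\rho$ and $b$ are evaluated at $q$. Put $s=\ip b\mu$ and $F=\sum b_i\tilde\cF_i$, and define $r$ and $\lambda$ by
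\[
F=16\pi^2r\big(\ln(1/r)+\Lambda(q)+1\big),\qquad\lambda=\ln(1/r)+\Lambda(q).
\]
Then $\mu=r(b+o(1))$ and $\dot F=16\pi^2\lambda\dot r$. By \eqref{tildeF},
\begin{equation}\label{r}
\lambda\dot r=-2\ip{\cM(\xi)b}\mu+O(r^2).
\end{equation}

\noindent\textbf{Step 2. The case $\rho>0$.}
Outside $\bigcup B_R(q_j)$, both $\UU/s$ and $\sum b_iPZ_i$ converge to $2\sqrt2\sum b_jG(\cdot,q_j)$. Inside, a direct computation gives
\[
\int_{B_R(q_i)}U_iZ_i=16\pi^2\mu_i\big(\ln(R/\mu_i)-1+o(1)\big),
\]
and the other terms of $\ip\UU{PZ_j}$ contribute $O(sR^2)$. Letting $t\to\infty$ and then $R\to0$ in \eqref{Fexp}, and using $\frac{40}{3}=\frac56\cdot16$, we find
\[
F=16\pi^2s\big(\ln(1/s)+\Lambda(q)+1+o(1)\big)+O(\delta).
\]
Thus $s=r+o(r/\lambda)+O(\delta/\lambda)$. By \eqref{conv}, the right side of \eqref{r} is $-2\rho s+O(r^{7/5})$. So
\[
\lambda\dot\lambda=2\rho+o(1/\lambda)+O\big(\delta/(r\lambda)\big).
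\]
By \eqref{align}, $\lambda=(2+o(1))\sqrt{\rho t}$. Fix a large $t_0$. On $[t_0,t]$ we have $r^2\gtrsim\cE+e^{-C\sqrt t}$, so $\int_{t_0}^t\delta^2/r^2\lesssim\sqrt t$. By the Cauchy--Schwarz inequality, $\int_{t_0}^t\delta/(r\lambda)\lesssim t^{1/4}\sqrt{\ln t}$. Therefore $\lambda^2=4\rho t+o(\sqrt t)$, that is, $\lambda=2\sqrt{\rho t}+o(1)$. This is (i).

\noindent\textbf{Step 3. The case $\rho=0$.}
Put $\sigma(t)=\int_t^\infty r^2$ and $X=r\sqrt\lambda$. Integrate \eqref{position} from $t$ to $\infty$. We have $\beta_i=o(X)$ and $\int_t^\infty\delta S\lesssim\cE+\sqrt{\sigma\cE}=o(r)$. Since $16\pi^2/E_*=6$,
\[
\xi-q=6\sigma\nabla\rho+o(\sigma+X).
\]
As $\cM(q)b=0$, we have $\ip{\cM(\xi)b}\mu=r\big(\nabla\rho\cdot(\xi-q)+o(|\xi-q|)\big)$. So \eqref{r} becomes
\begin{equation}\label{deg}
\lambda\dot r=-r\big(12|\nabla\rho|^2\sigma+o(\sigma+X)\big).
\end{equation}
In the variable $\sigma$ this reads $dX^2/d\sigma=24|\nabla\rho|^2\sigma+o(\sigma+X)$, with $X\to0$ as $\sigma\to0$. Integration gives first $X\lesssim\sigma$, and then $X=(2\sqrt3|\nabla\rho|+o(1))\sigma$. Inserting this in \eqref{deg}, we obtain
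\[
\frac d{dt}\frac{\sqrt\lambda}r=2\sqrt3|\nabla\rho|+o(1).
\]
Hence $\lambda=(1+o(1))\ln t$, and (ii) follows. \qed

\section{Existence of blow-up: proof of Theorem \ref{thm2}}

We use a shooting argument in which the exit time is defined by the energy. Let $\cQ=\bar B_{2r}(q)\subset\Omega_k$ contain no singular point. For a large constant $A$ and small $s>0$, consider the positive data
\[
u_0=\sum_i(1+\alpha_i)PU_{s,y_i},\qquad(\alpha,y)\in\mathcal B=\{|\alpha|\le As,\ |y-q|\le r\}.
\]
Decompose $u_0=\UU+w$ according to \eqref{orth}. The parameters differ from $(s,y_i)$ by $O(s^2)$. For functions of this form define $\gamma_i(u)=\int wU_i^3$. By \eqref{Eexp}, \eqref{w} and $\int WZ_aW^2=0$, for small $s$
\[
\cE(0)\le Cs^2-c|\alpha|^2,\qquad\gamma(u_0)=4E_*\alpha+O(s^2),
\]
where $c$ and $C$ do not depend on $A$. Fix $A$ so that $\cE(0)<0$ when $|\alpha|=As$. Let $T=T(\alpha,y)$ be the first time at which $\cE\le0$, or the maximal existence time if there is none.

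\noindent\textbf{Step 1. The solution is trapped until time $T$.}
Fix a small $\epsilon$, and suppose $T>0$. Then $u_0$ is $K_0$-balanced with $K_0$ independent of $s$. Consider an interval $[0,t_0]\subset[0,T)$ on which $u$ is in the regime $\cS(\cQ,\epsilon)$. By Lemmas \ref{persist} and \ref{loja}, $u$ is $K$-balanced there, and $(\mu,\xi)$ moves by $O(s^{2/5})$.

We claim that also $\|w(t_0)\|\to0$ uniformly as $s\to0$. Take any sequence of such solutions and times with $s\to0$. The initial data form a stationary sequence, and the dissipation is at most $\cE(0)\to0$. By Lemma \ref{prop}, $u(t_0)$ is stationary. As in Lemma \ref{bubbles}(a), it has the profile $W$ at each $(\mu_i,\xi_i)$. Its energy tends to $kE_*$, so \eqref{dec} leaves no room for another profile or for a remainder. This proves the claim.

By continuity, for small $s$ the regime persists on $[0,T)$. Suppose that $T<\infty$ is the maximal existence time. By \eqref{x}, or by the short time bound in the proof of Lemma \ref{persist}, the scales are bounded below. So $\UU$ is bounded. Rescaling at points where $u$ reaches a new maximum, and using parabolic regularity, we get $\limsup_{t\to T}\|w\|_{L^4}\ge c$ with $c$ independent of $\epsilon$. This is impossible for small $\epsilon$.

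Thus either $T=\infty$, or the solution continues past $T$. Moreover $\dot\cE=-\delta^2\lesssim-|\mu|^4<0$ whenever $\cE=0$. So $\min\{T,n\}$ is continuous on $\mathcal B$ for every integer $n$.

\noindent\textbf{Step 2. A degree argument.}
With $t_n=\min\{T,n\}$, define the continuous map
\[
\Psi_n(\alpha,y)=\Big(\gamma(u(t_n)),\ \xi(t_n)-q-|\mu(t_n)|^{1/2}\nabla\rho(q)\Big).
\]
If $|\alpha|=As$, then $t_n=0$ and the first component has positive scalar product with $\alpha$. If $|y-q|=r$, the second component is $y-q+o(1)$. So $\Psi_n$ is homotopic to $(\alpha,y-q)$ without zeros on $\pp\mathcal B$, and it has a zero $(\alpha^n,y^n)$.

At this zero and at time $t_n$, we have $\rho(\xi)\gtrsim|\mu|^{1/2}$, because $\rho(q)>0$ or $\rho(q)=0\ne\nabla\rho(q)$. Since $\gamma=0$, Lemma \ref{lin2}(b) and the first bound in \eqref{w} give $E(u)\ge E(\UU)-C|\mu|^3$. By \eqref{Eexp},
\[
\cE(t_n)\ge c|\mu|^{5/2}-C|\mu|^3>0 .
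\]
Hence $t_n=n<T$. For $t\le n$, Lemma \ref{loja} and \eqref{speed} then give
\begin{equation}\label{target}
|\xi(t)-q|\lesssim\cE(t)^{1/10}+|\mu(t)|^{1/2},
\end{equation}
uniformly in $n$.

\noindent\textbf{Step 3. Passage to the limit.}
Let $(\alpha,y)$ be a limit point of $(\alpha^n,y^n)$. By continuity $T(\alpha,y)=\infty$, and the corresponding solution satisfies \eqref{target} for all $t$. By Lemma \ref{loja}, $\mu(t)$ converges and $\int^\infty|\mu|^2<\infty$. So $\mu\to0$ and $u$ is unbounded. Theorem \ref{thm1} applies, with $k$ bubbles because $0\le\cE\le Cs^2$. Then $\cE\to0$, and \eqref{target} gives $\xi(t)\to q$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By Pohozaev's identity there is no positive steady state. By Lemma \ref{star} there is no singular configuration. Now apply Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\section{Linear theory}

We collect the linear estimates used above. Let $\mathcal T\phi=(-\Delta)^{-1}(3U^2\phi)$ on $\R^4$.

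\begin{lemma}\label{lin1}
If $\ell_{\mu,\xi}(\phi)=0$ and the left sides are finite, then
\[
\int|\phi|U^3\lesssim\int|\phi-\mathcal T\phi|U^3,\qquad\|\phi\|_{L^{16}}\lesssim\|\phi-\mathcal T\phi\|_{L^{16}},
\]
with constants independent of $\mu$ and $\xi$.
\end{lemma}
\begin{proof}
By scaling, let $U=W$. Stereographic projection of $\phi/W$ identifies $L^1(W^3dx)$ with $L^1(S^4)$. It turns $\mathcal T$ into a multiple of the inverse of the conformal Laplacian. So $\mathcal T$ is compact on this space, and its fixed points are the first spherical harmonics, that is, the span of the $Z_a$.

The operator $\mathcal T$ is also compact on $L^{16}\subset L^1(W^3dx)$. Indeed $(-\Delta)^{-1}$ maps $L^{16/9}$ to $L^{16}$, and $W^2$ can be approximated in $L^2$ by compactly supported smooth functions. As $\ell_{1,0}$ is injective on the span of the $Z_a$, both bounds follow from the Fredholm alternative.
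\end{proof}

We recall a standard consequence of the $L^p$ theory. If $\Delta f+\mathcal Vf=v$ in a smooth domain $\mathcal O$ and $\|\mathcal V\|_{L^2(\mathcal O)}$ is small, then
\begin{equation}\label{standard}
\|f\|_{L^{16}(\mathcal O')}+\|f\|_{W^{2,16/9}(\mathcal O')}\lesssim\|f\|_{L^1(\mathcal O)}+\|v\|_{L^2(\mathcal O)}
\end{equation}
for $\mathcal O'\Subset\mathcal O$. It also holds up to a smooth part of $\pp\mathcal O$ on which $f=0$.

\begin{lemma}\label{local}
Let $u\ge0$ solve $\Delta u+u^3=v$ in $B_{2R}=B_{2R}(\xi)$ and satisfy \eqref{orth}. Assume that $\mu$ and $\|z\|_{L^4(B_{2R})}$ are small, and that $\mu+\|z\|_{L^1(B_{2R})}+\|v\|_{L^2(B_{2R})}\lesssim S$. Then, with all norms and integrals taken over $B_R$,
\begin{gather}
\|z\|_{L^{16}}\lesssim S,\label{loc1}\\
\int|u^3-U^3|+\int N\rr^{-2}\lesssim S^2,\qquad\int N|Y|\lesssim\mu^{1/2}S^2,\label{loc2}\\
\int(U^2|z|+Uz^2)\rr^{-1}+\mu\|z^2\rr^{-1}\|_{L^2}\lesssim\mu^{3/4}S .\label{loc3}
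\end{gather}
\end{lemma}
\begin{proof}
Let $\chi=\eta(|x-\xi|/R)$. Then $(\Delta+3U^2)(\chi z)=\chi v-\chi N+[\Delta,\chi]z$. In $L^{16/9}$, the commutator is $O(S)$ by \eqref{standard} on an annulus. Also
\[
\|\chi N\|_{L^{16/9}}\le\|(u+2U)z\|_{L^2(B_{2R})}\|\chi z\|_{L^{16}},
\]
and the first factor is small. So Lemma \ref{lin1} gives \eqref{loc1}.

The other bounds follow from H\"older's inequality. We use $N\lesssim Uz^2+|z|^3$, $U\lesssim\mu\rr^{-2}$ and $|Y|\lesssim\mu\rr^{-3}$. One factor $z$ is placed in $L^4$ in the terms $|z|^3$ of \eqref{loc2} and in the quadratic terms of \eqref{loc3}, and all other factors $z$ are placed in $L^{16}$.
\end{proof}

\begin{lemma}\label{lin2}
Let the centers lie in a compact subset of $\Omega$, and let $|\mu|+\varepsilon$ be small. For $w\in H_0^1(\Omega)$ put $\ell(w)=\sum_i|\ell_{\mu_i,\xi_i}(w)|$. Then
\begin{itemize}
\item[(a)] $\|w\|\lesssim\|\Delta w+3\UU^2w\|_{H^{-1}}+\ell(w)$;
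\item[(b)] $\|w\|^2-3\int\UU^2w^2\ge c\|w\|^2-C\ell(w)^2-C\sum_i\big(\int wU_i^3\big)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
This is essentially the coercivity lemma of \cite{BC}. If either statement fails, there is a sequence with $|\mu|+\varepsilon\to0$, $\|w\|=1$ and $\ell(w)\to0$. Let $\varphi_i$ be the weak limit of $w^{\mu_i,\xi_i}$. Then $\ell_{1,0}(\varphi_i)=0$, $\sum\|\varphi_i\|^2\le1$, and $\int\UU^2w^2\to\sum\int W^2\varphi_i^2$. In both cases we get $3\sum\int W^2\varphi_i^2\ge1$.

In case (a), $\Delta\varphi_i+3W^2\varphi_i=0$, so $\varphi_i=0$. In case (b), $\int W^3\varphi_i=0$. By the spectrum of the Laplacian on $S^4$, this implies $3\int W^2\varphi_i^2\le\|\varphi_i\|^2$, with equality only on the span of the $Z_a$. Equality must hold for each $i$, so again $\varphi_i=0$. Both cases are contradictory.
\end{proof}

\appendix
\section{Estimates for Green's functions}

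\begin{lemma}\label{green}
Let $0<R<\frac14$. There is $A\geq 4$ such that the following hold for small $h$ and $\mu$, with uniform constants. Let $\xi\in\Omega^h=\Omega/h$ with $1\le d(\xi)\le3$. Put $\nn=\nabla d(\xi)$, let $G$ be the Green function of $\Omega^h$, and set
\[
\Sigma=\{y\in\Omega^h:\ R\le|y-\xi|\le A,\ d(y)\le d(\xi)-1/A\}.
\]
\begin{itemize}
\item[(a)] $\nn\cdot\nabla_xG(\xi,y)\ge-C\1_\Sigma(y)$ for $|y-\xi|\ge R$.
\item[(b)] $\nn\cdot\nabla(U-PU)(\xi)\le-c\mu$.
\item[(c)] $\|\cK f\|_{L^1(B_{2A}(\xi))}+\|\cK f\|_{L^1(\pp B_{1/2}(\xi))}\lesssim\|f\|_{L^2(\Omega^h)}$. If $f\ge0$, then also $\|\cK f\|_{L^1(B_{2A}(\xi))}\lesssim\|\cK f\|_{L^1(\pp B_{1/2}(\xi))}$.
\end{itemize}
\end{lemma}
\begin{proof}
After rigid motions, $\Omega^h$ converges smoothly near $\xi$ to $\{x_4>0\}$, and $\nn$ converges to the fourth coordinate vector. Let $\bar y$ denote the reflection of $y$.

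(a) The gradient is bounded for $|y-\xi|\ge R$, since $G\le|x-y|^{-2}$. If no $A$ works, there are $h_l\to0$ and $y_l$ with $\nn\cdot\nabla_xG(\xi_l,y_l)<0$, such that either $|y_l-\xi_l|\to\infty$, or $y_l\to y$ and $\xi_l\to\xi$ with $y_4\ge\xi_4$, $y\neq\xi$.

In the first case, by the boundary Harnack inequality, $G(\cdot,y_l)/G(\xi_l,y_l)$ converges to a positive harmonic function in the half-space that vanishes on the boundary. This is a multiple of $x_4$, whose $x_4$-derivative is positive. In the second case $G(x,y_l)\to|x-y|^{-2}-|x-\bar y|^{-2}$, whose $x_4$-derivative at $\xi$ is
\[
\frac{2(y_4-\xi_4)}{|\xi-y|^4}+\frac{2(y_4+\xi_4)}{|\xi-\bar y|^4}>0 .
\]
Both cases give a contradiction.

(b) The harmonic function $(U-PU)/\mu$ converges to $2\sqrt2|x-\bar\xi|^{-2}$.

(c) Let $\theta_1$ and $\theta_2$ be the Green potentials of $\1_{B_{2A}(\xi)}$ and of the surface measure of $\pp B_{1/2}(\xi)$. In $\Omega^h\cap B_{3A}(\xi)$ we have $\theta_1\lesssim d\sim\theta_2$, by boundary estimates and Hopf's lemma. By the maximum principle, $\theta_1\lesssim\theta_2$ everywhere. The scale invariant bound $G(x,y)\lesssim d(y)|x-y|^{-3}$ of \cite{GW} gives $\theta_2\lesssim(1+|x-\xi|)^{-3}\in L^2(\R^4)$. Both statements follow by duality.
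\end{proof}

The last lemma is a Pohozaev argument of the kind used by Grossi and Takahashi \cite{GT}.

\begin{lemma}\label{star}
A star-shaped domain has no singular configuration.
\end{lemma}
\begin{proof}
Let $x\cdot\nu\ge0$ on $\pp\Omega$, let $q$ be singular, and put $g=\sum b_jG(\cdot,q_j)$. At $q_i$, the function $g-b_i|x-q_i|^{-2}$ has the value $-(\cM b)_i=0$ and the gradient $-\nabla_{q_i}\rho/(2b_i)=0$. The field
\[
(x\cdot\nabla g+g)\nabla g-\tfrac12|\nabla g|^2x
\]
is divergence free away from the $q_i$. Its flux through $\pp B_R(q_i)$ vanishes when $g$ is replaced by $b_i|x-q_i|^{-2}$, and the remaining terms are $O(R)$. Hence $\int_{\pp\Omega}(x\cdot\nu)|\nabla g|^2=0$. This contradicts Hopf's lemma, since $\int_{\pp\Omega}x\cdot\nu>0$.
\end{proof}

\end{document}
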